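# Finitely presented nilsemigroups: the identity $x^2=0$ and an embedding theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ivanov-Pogodaev and Kanel-Belov constructed an infinite finitely presented semigroup with the identity $x^9=0$. We obtain $x^2=0$ with three generators and $x^3=0$ with two; both results are optimal. More generally, every recursively presented semigroup with the identity $x^n=0$ embeds in a finitely presented semigroup with the same identity, and every recursively presented nilsemigroup embeds in a finitely presented one. We also show that finitely many identities $W=0$ hold in some infinite finitely presented semigroup exactly when all the words $W$ are avoidable.

## 1. Introduction

This paper concerns nilsemigroups given by finitely many relations. The simplest of its results is the following.

**Theorem.** *There is an infinite finitely presented semigroup with three generators that satisfies the identity $x^2=0$.*

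Finite presentation is meant in the class of all semigroups, so the identity has to follow from the relations. We first recall the two groups of problems to which this theorem belongs.

### 1.1. Problems of Burnside type

Infinite finitely generated periodic groups were found by Golod [7], and groups of bounded exponent by Novikov and Adian [12]. For semigroups, examples come from Thue's square-free ternary and cube-free binary words [17]. They give infinite semigroups with three generators and $x^2=0$, and with two generators and $x^3=0$.

A word $W$ in variables is *unavoidable* if, over each finite alphabet, every sufficiently long word has a factor obtained from $W$ by substituting nonempty words for the variables. Otherwise it is *avoidable*. These words were characterized by Bean, Ehrenfeucht and McNulty [1] and by Zimin [18]. Sapir [15] used them to describe the locally finite, finitely based varieties of nilsemigroups. The infinite semigroups in these works are given by infinitely many relations.

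### 1.2. Problems of finite presentation

Shevrin and Sapir asked whether a finitely presented nilsemigroup can be infinite. Ivanov-Pogodaev and Kanel-Belov [9] gave an example, with the identity $x^9=0$, using paths on hierarchical complexes. Their argument was later shortened with the same exponent [10]. Recently OpenAI [13] constructed an infinite-dimensional finitely presented nil algebra and an infinite finitely presented periodic group. The nilpotency indices in [13] are allowed to depend on the element.

The *index* of a nilsemigroup is the least $n$ for which it satisfies $x^n=0$. The last section of [9] records three questions of Shevrin about infinite finitely presented nilsemigroups.

**Question 1.** *How few generators can such a semigroup of finite index have?*

**Question 2.** *How small can its index be?*

**Question 3.** *Must its index be finite?*

We answer them through an analogue of the embedding theorems of Higman [8] for groups and Murskii [11] for semigroups. Those theorems do not preserve periodicity. A *recursively presented* semigroup has finitely or countably many generators and a recursively enumerable set of defining relations.

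**Theorem 1.1.** *Let $T$ be a recursively presented nilsemigroup.*

1. *If $T$ satisfies $x^2=0$, it embeds in a finitely presented semigroup with three generators satisfying $x^2=0$.*
2. *If $T$ satisfies $x^n=0$ with $n\ge3$, it embeds in a finitely presented semigroup with two generators satisfying $x^n=0$.*
3. *In any case, $T$ embeds in a finitely presented nilsemigroup with two generators.*

**Corollary 1.2.**

1. *An infinite finitely presented semigroup with $m$ generators and the identity $x^n=0$ exists if and only if $m\ge2$, $n\ge2$ and $(m,n)\ne(2,2)$.*
2. *There is a finitely presented nilsemigroup with two generators and infinite index.*
3. *There is a finitely presented semigroup satisfying $x^2=0$ whose word problem is undecidable.*
4. *For each $n\geq 2$, one finitely presented semigroup satisfying $x^n=0$ contains all recursively presented semigroups with this identity.*

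Thus the answers to Shevrin's questions are two, two, and no. For general identities $W=0$ we prove the following.

**Theorem 1.3.** *A set of identities $W=0$ in finitely many variables holds in some infinite finitely presented semigroup if and only if all the words $W$ are avoidable.*

## 2. Finite presentations and computation

### 2.1. Scheme of the proof

A Turing machine can be written as finitely many relations, but its tape contains long periodic words that no relation touches. So we first need a semigroup in which squares vanish without help from a distant head. We obtain it from a hierarchy of presentations, each simulating the next.

Self-simulation is due to Gács [6] and, in the fixed-point form used here, to Durand, Romashchenko and Shen [5]. It was applied to word relations in [13]. There, too, blocks encode the letters of the next level, and unfinished or false computations have to be removed. Section 3 is a version of that method, proved in full because we need exact control of lengths. No result of [9] or [13] is used.

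For the embedding theorem we write words of this first semigroup on a separate track of a tape, where they destroy every square. One difficulty remains. A power of a word may begin and end with incomplete tapes, which cannot be processed, and this would raise the exponent. We therefore first pass to a semigroup that records each element of $T$ fifteen times and tolerates the loss of fourteen consecutive letters.

### 2.2. Semigroups of paths

We use relations $u=v$ and $u=0$ with nonempty words $u,v$. The left side of a relation $u=0$ is called *forbidden*. Two words are equal if relations of the first form lead from one to the other, or if both can be transformed into words with a forbidden factor. In a nilsemigroup the zero is a power $a^n$ of a generator. Replacing $0$ by $a^n$ and adding $a^nb=ba^n=a^n$ for all generators $b$ gives an ordinary presentation on the same generators.

Our letters will usually be edges of a directed graph. In that case every two-letter word that is not a path is forbidden, and the two sides of every relation $u=v$ are paths with the same ends.

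An *invariant* is a function on paths that is unchanged by the relations $u=v$ and is zero on paths with a forbidden factor. Equal paths have the same invariant, and paths equal to zero have invariant zero.

### 2.3. Machines

A *machine* is a deterministic Turing machine with one tape of several tracks. It recognizes the end cells of its tape and never leaves it. It starts on the first cell, and halts either by *stopping* on the first cell or by *rejecting*. Any other halt counts as a rejection. Every linear-space computation can be done by a machine, after enlarging the tape alphabet.

**Proposition 2.1 (On halting).** *From a machine $\mathcal M$ one can effectively construct a machine $\widehat{\mathcal M}$, with additional tracks, that halts from every configuration. Started in its initial state, it gives the same result as $\mathcal M$ whenever $\mathcal M$ halts, whatever the additional tracks contain.*

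**Proof.** The new machine first initializes a marker for the simulated head and a counter. The base of the counter is large enough to count all configurations of $\mathcal M$ on the tape. The machine then sweeps repeatedly from the first cell to the last and back. Each double sweep simulates one step and adds one to the counter, and overflow causes rejection.

The direction of a sweep is determined by the state, so from any configuration the current sweep ends. Initialization is never re-entered, and the counter bounds the number of remaining sweeps. ∎

We use two further facts.

* *The recursion theorem* ([16], Theorem 6.3 and its proof). Given an algorithm with two inputs, there is a Turing machine that writes down its own description, using additional space independent of its input, and then runs the algorithm on this description and that input.
* *Reingold's theorem* [14]. Connectivity of two vertices in an undirected graph with $N$ vertices is decidable in space $O(\log N)$.

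### 2.4. Contents of the sections

Sections 3 and 4 construct the hierarchy and prove Theorem 1.3. Section 5 introduces the fifteen copies. Sections 6 and 7 give a finite presentation containing $T$. Section 8 reduces the number of generators and completes the proofs.

## 3. The hierarchical construction

### 3.1. One level

Fix a power of two $K\ge16$. Let $\mathcal N$ be a machine that halts from every configuration and has a binary first track. Write $\bar\gamma$ for the first-track bit of a tape symbol $\gamma$. For $L=2^k\ge4$ we define a presentation $P(\mathcal N,k)$.

A vertex has an *address* $i\in\mathbb Z/KL$ and a *type*. The type is $*$, $j^-$ or $j^+$, where $0<j<2L$ and $j\equiv i\pmod L$. Put $0^-=(2L)^+=*$.

A letter with address $i$ leads from address $i-1$ to address $i$. It has one of the following forms, where $1\le j\le2L$, $j\equiv i\pmod L$, and $q$ is a state of $\mathcal N$.

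| Letter | Meaning | Types of its ends |
|---|---|---|
| $0$ or $1$, as a bit | stored bit | $*\to *$ |
| $(j,\gamma,-)$, $j<2L$ | cell left of a head | $(j-1)^-\to j^-$ |
| $(j,\gamma,q)$ | cell with a head | $(j-1)^-\to j^+$ |
| $(j,\gamma,+)$, $j>1$ | cell right of a head or printer | $(j-1)^+\to j^+$ |
| $(j,\gamma,\mathsf p)$ | printer | $*\to j^+$ |

Besides forbidding non-paths, we impose the following relations at all addresses.

**(a)** The steps of $\mathcal N$ on a tape of $2L$ cells. For example, a move to the right is
$$(j,\gamma,q)(j+1,\delta,+)=(j,\gamma',-)(j+1,\delta,q').$$

**(b)** A rejecting head is zero, and $(1,\gamma,q_{\rm stop})=(1,\gamma,\mathsf p)$.

**(c)** $(j,\gamma,\mathsf p)(j+1,\delta,+)=\bar\gamma\,(j+1,\delta,\mathsf p)$ and $(2L,\gamma,\mathsf p)=\bar\gamma$.

**(d)** $(1,\gamma,q_{\rm start})=(1,\gamma,\mathsf p)$.

All these relations preserve length and involve at most two letters on each side. A *gate* is a vertex of type $*$ whose address is divisible by $L$.

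**Proposition 3.1 (On reduction to bits).** *From any vertex, a path reaches the next gate within $2L$ steps. Applying* (a)–(c) *from left to right turns any path between gates into zero or into a uniquely determined word of bits.*

**Proof.** A vertex with address divisible by $L$ is either a gate or has type $L^\pm$. In the second case a gate follows after $L$ steps. This proves the first assertion.

By the table, a path between consecutive gates is one of the following:

* $L$ bits;
* a whole tape with exactly one head;
* some bits, possibly none, followed by a printer and the rest of a tape.

A head runs deterministically until it rejects or becomes a printer. A printer turns the rest of its tape into bits. Different tapes do not interact in this process. ∎

### 3.2. Passage to the next level

For fixed $\mathcal N$, a letter of $P(\mathcal N,k)$ is described by $O(k)$ bits. For large $k$, pad these descriptions with zeros to length $2^{k-1}$. Add all the remaining binary strings of that length as further letters, each equal to zero. The alphabet is now $\{0,1\}^{2^{k-1}}$.

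**Proposition 3.2 (On the fixed point).** *There are $k_0$ and a machine $\mathcal M$, with two binary tracks and a work track, with the following property for all $k\ge k_0$. Let a tape of length $2^{k+1}$ carry $ab$ on the first track and $cd$ on the second, where $a,b,c,d$ are letters of $P(\widehat{\mathcal M},k+1)$.*

* *If $ab$ has a forbidden factor, $\mathcal M$ rejects.*
* *Otherwise, if $cd$ is obtained from $ab$ by one application of a relation, in either direction, $\mathcal M$ stops with $cd$ on the first track.*
* *In all other cases it stops with $ab$ on the first track.*

*The initial content of the work track is irrelevant.*

**Proof.** Consider the following algorithm, given the description of any machine $\mathcal M$. It finds $k$ from the length of the tape, constructs $\widehat{\mathcal M}$, checks the padding of the four letters, and compares their short descriptions with the table and with (a)–(d). It then acts as stated. For fixed $\mathcal M$ its work space is polynomial in $k$, apart from position markers.

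Apply the recursion theorem to this algorithm, clearing the work track first. For the resulting $\mathcal M$ and all sufficiently large $k$, the work fits on $2^{k+1}$ cells. ∎

Increase $k_0$ so that the padding is possible and $2^{k_0}\ge K$. For $k\ge k_0$ let $S_k$ be the semigroup presented by $P(\widehat{\mathcal M},k)$.

A letter of $S_{k+1}$ is a string of $L=2^k$ bits. A word $w$ in these letters therefore gives a path $\varphi(w)$ of bits in $S_k$, starting at any chosen gate.

**Proposition 3.3 (On simulation).** *If $|w|\ge2$, then $\varphi(w)=0$ in $S_k$ if and only if $w=0$ in $S_{k+1}$.*

**Proof.** Every application of a relation to $w$ takes place inside a two-letter factor $ab$. Applying (c) backwards, we can turn $\varphi(ab)$ into a tape with a printer on the first cell, with $ab$ on the first track and any desired $cd$ on the second. Now apply (d), run the machine and print. This reproduces the given relation, or yields zero if $ab$ has a forbidden factor. Hence $w=0$ implies $\varphi(w)=0$.

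Conversely, assign to each path between gates the element of $S_{k+1}$ spelled by the bits of Proposition 3.1, or zero if a rejection occurs. Relations (a)–(c) preserve this element, since they are steps of the deterministic reduction. Relation (d) replaces a factor $ab$ by the result of the machine, which equals $ab$ in $S_{k+1}$ by Proposition 3.2. We have an invariant whose value on $\varphi(w)$ is $w$. ∎

**Corollary 3.4.** *The semigroup $S_{k_0}$ has nonzero words of every length. In particular, it is infinite.*

**Proof.** No relation applies to two bits with addresses $1,2$, so they form a nonzero word in every $S_k$. Repeated application of $\varphi$ gives arbitrarily long nonzero words in $S_{k_0}$. Their factors are nonzero too, and nonzero words of different lengths are distinct. ∎

## 4. Repetitions in nonzero words

Put $\ell_0(k)=1$ and $\ell_t(k)=2^k2^{k+1}\cdots2^{k+t-1}$. We abbreviate $\ell_t(k_0)$ to $\ell_t$.

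**Proposition 4.1 (On the distance between repetitions).** *If $uvu\ne0$ in $S_k$ and $|u|\ge8\ell_t(k)-7$, then $K\ell_{t+1}(k)$ divides $|uv|$.*

**Proof.** We use induction on $t$, for all $k$ at once. Let $L=2^k$. For $t=0$, the two occurrences of $u$ start at the same address, so $KL$ divides $|uv|$.

Let $t\ge1$. Cut $u$ at its first and last gates, writing $u=pu_0s$. Then $|u_0|>|u|-4L$. Both $u_0$ and $v_0=svp$ lead from a gate to a gate, and $u_0v_0u_0$ is a factor of $uvu$.

By Proposition 3.1 this factor equals $\varphi(u'v'u')$, where $|u'|=|u_0|/L$ and $|u'v'|=|uv|/L$. Moreover,
$$|u'|>8\ell_{t-1}(k+1)-\frac7L-4\ \ge\ 8\ell_{t-1}(k+1)-7 .$$
By Proposition 3.3, $u'v'u'\ne0$ in $S_{k+1}$. By induction, $K\ell_t(k+1)$ divides $|u'v'|$. Multiplying by $L$ gives the assertion. ∎

The *scale* of a nonempty word $u$ is the number $t$ with $8\ell_t-7\le|u|<8\ell_{t+1}-7$.

**Corollary 4.2.** *In $S_{k_0}$ we have $uvu=0$ whenever $u$ is nonempty and $|v|\le|u|$. In particular, $S_{k_0}$ satisfies $x^2=0$.*

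**Proof.** If $u$ has scale $t$ and $uvu\ne0$, then $|uv|\ge16\ell_{t+1}>2|u|$. ∎

The next argument is in the spirit of the avoiding sequences of [1, 15, 18].

**Proof of Theorem 1.3.** An infinite finitely generated semigroup has arbitrarily long nonzero words. If it satisfies $W=0$, these words avoid $W$. This proves necessity.

For sufficiency, suppose there are $d$ variables, and carry out the construction with $K>8d$. We show that if a value $\theta(W)$ is nonzero in $S_{k_0}$, then $W$ is unavoidable.

Number the positions of the word $\theta(W)$. Put $N_{-1}=1$ and $N_t=K\ell_{t+1}$ for $t\ge0$. If $\theta(x)$ has scale $t$, all occurrences of the variable $x$ start at positions congruent modulo $N_t$, by Proposition 4.1. Also $|\theta(x)|<8N_t/K$.

Starting from $r_{-1}=0$, we choose residues $r_t$ modulo $N_t$ such that:

* $r_t\equiv r_{t-1}\pmod{N_{t-1}}$;
* no variable of scale $t$ covers a position congruent to $r_t$ modulo $N_t$.

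This is possible. The number $8N_t/K$ is a multiple of $N_{t-1}$, so each variable of scale $t$ excludes at most the fraction $8/K$ of the candidates, and $8d/K<1$.

Label an integer $p$ by $(t,\ p\bmod N_t)$, where $t$ is least with $p\not\equiv r_t\pmod{N_t}$. Inside a variable of scale $t$ the labels are defined and depend only on $p\bmod N_t$. Hence all occurrences of a variable receive the same word of labels, and the labels of $\theta(W)$ form a value of $W$.

Let $Z_t$ be the word of labels strictly between two consecutive integers congruent to $r_t$ modulo $N_t$. The value of $W$ just obtained is a factor of $Z_t$ for large $t$. It remains to see that $Z_t$, with the labels regarded as variables, is unavoidable.

The word $Z_0$ consists of distinct variables, and
$$Z_t=Z_{t-1}\,a_1\,Z_{t-1}\,a_2\cdots a_s\,Z_{t-1}$$
with distinct new variables $a_i$. Suppose $Z_{t-1}$ is unavoidable. Divide a very long word into blocks of a fixed length, each long enough to contain a value of $Z_{t-1}$, separated by single letters. Some block occurs $s+1$ times, and this gives a value of $Z_t$. ∎

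## 5. A semigroup of paths with fifteen copies of $T$

From now on $T$ is a recursively presented nilsemigroup generated by a set $X$. If an identity $x^n=0$ is given, $n\ge2$ denotes its exponent. If $T$ is only assumed to be nil, statements containing $n$ are asserted for all sufficiently large $n$, depending on the words involved.

Consider the graph with vertex set $\mathbb Z^{14}$ and edges $(\lambda,i,z,\mu)$ from $\lambda$ to $\mu$. Here $i\in\{0,\dots,14\}$ is the *number* of the edge, $z\in X^+$ is its *label*, and
$$\mu_i<\lambda_i,\qquad \mu_{i+1}>\lambda_{i+1},\qquad \mu_j=\lambda_j\quad(j\ne i,i+1).$$
The conditions on the nonexistent coordinates $0$ and $15$ are omitted.

For a path $w$, let $\pi_i(w)$ be the product of the labels of its edges with number $i$, taken in $T$ with an identity element adjoined. We use three terms.

* Two paths are *similar* if they have the same ends and the same $\pi_i$ for all $i$.
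* A word is *null* if it is not a path or if some $\pi_i$ is zero.
* A word is *short* if its length is $1,2,4,5$ or $7$.

Let $Q$ be the semigroup generated by the edges, with the following relations:

* $w=w'$ for short similar paths with $|w|\equiv|w'|\pmod3$;
* $w=0$ for short null words $w$.

This set of relations is recursively enumerable. The restriction on lengths modulo $3$ will be used in Section 6.

**Proposition 5.1 (On sorting).** *Every path is equal in $Q$ to a similar path of the same length whose edge numbers do not decrease.*

**Proof.** Consider consecutive edges with numbers $j>i$, in this order. If $j>i+1$, they change disjoint sets of coordinates and can be interchanged. If $j=i+1$, their only common coordinate is $j$, which first falls and then rises. We interchange them by letting it first rise above both end values and then fall. In both cases the labels are kept, and we have used a relation of length two. ∎

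**Proposition 5.2 (On the embedding in $Q$).** *For $z\in X^+$ let $\psi(z)$ be the closed path at the origin whose edges have numbers $0,1,\dots,14$ and label $z$, with each coordinate rising to $1$ and returning to $0$. Then $\psi$ induces an embedding of $T$ in $Q$ preserving zero.*

**Proof.** If $z=z'$ or $z=0$ in $T$, relations of length one give $\psi(z)=\psi(z')$ or $\psi(z)=0$.

Sort $\psi(z)\psi(z')$. It becomes fifteen pairs of edges, the two edges of each pair having the same number. Each pair is similar to one edge with label $zz'$. We contract three consecutive pairs at a time, including one neighbouring edge in the relation, so that its sides have lengths $7$ and $4$. After five steps there is one edge of each number. Relations of length two then bring the maximum of each coordinate to $1$. Thus $\psi(z)\psi(z')=\psi(zz')$.

Finally, the function equal to zero on null paths and to $\pi_0$ on the others is an invariant. Its value on $\psi(z)$ is $z$. ∎

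**Proposition 5.3 (On powers with gaps).** *Let $U$ be nonempty and $|V|\le14$. Then $U(VU)^{n-1}=0$ in $Q$. If $|UV|\le14$, then $UVU=0$.*

**Proof.** We may assume that $UVU$ is a path, so that $UV$ is a closed path. An edge with number $i$ lowers coordinate $i$ and raises coordinate $i+1$. To restore them, a closed path must also contain the numbers $i-1$ and $i+1$, whenever these exist. Hence $UV$ contains all fifteen numbers. This proves the second assertion.

Some number $i$ is absent from $V$, and so occurs in $U$. Therefore
$$\pi_i\bigl(U(VU)^{n-1}\bigr)=\pi_i(U)^n=0 .$$
Sort this path. Four consecutive edges with number $i$ are similar to one edge, so we can reduce the edges with this number to at most three. The other numbers are still present, so these edges lie in a factor of length four. That factor is null. ∎

## 6. Coding of paths and local transformations

We now simulate $Q$ by a finite presentation. Each letter of $Q$ will be stored on a tape of its own.

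### 6.1. The guard

Take $S_{k_0}$ with $K=16$. Replace each relation on single letters by the relations obtained from it by multiplying by one letter on the left or on the right. Equality of words of length at least two is unaffected, and all letters become nonzero.

Take two disjoint copies of this presentation, with letters of the *first* and *second kind*. Forbid a letter of the second kind followed by one of the first. Call the resulting semigroup $\Sigma$. A *seam* is a letter of the first kind followed by one of the second.

**Proposition 6.1 (On the guard).**

1. *Every relation of $\Sigma$ has the form $ab=cd$, with all four letters of one kind, or $ab=0$, where $ab$ is not a seam.*
2. *If $u$ is nonempty and $|v|\le1$, then $uvu=0$.*
3. *There are nonzero words of every length, consisting of letters of the first kind or having a seam at any prescribed place.*
4. *Equality to zero is decidable in linear space.*

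**Proof.** Assertion 1 holds by construction. For 2, if both kinds occur in $uv$, then $uvu$ contains a forbidden pair; otherwise use Corollary 4.2. Assertion 3 follows from Corollary 3.4, since no relation acts across a seam.

For 4, the words of length $m$, joined by single applications of relations, form an undirected graph with $2^{O(m)}$ vertices. Adjacency is computable in space $O(m)$. Apply Reingold's theorem to the given word and, in turn, to each word with a forbidden factor. ∎

### 6.2. Records and chambers

Write each letter $y$ of $Q$ as a string $[y]$ over a fixed finite alphabet, listing its components in a standard way and adding an end mark. Extend this notation to words by concatenation. Let $[0]$, $\sim$ and $\square$ be three more symbols. A *record* is a string of one of two types:
$$[w]\,\square^j,\qquad\qquad [w]\sim[w']\,\square^j .$$
In the first type, $w$ is any short word. In the second, $w=w'$ must appear within $j$ steps of a fixed enumeration of the relations of $Q$, and $w'$ may be the symbol $0$. Records can be recognized in linear space.

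Our graph has nine vertices $a,a^-,a^+$, where $a\in\mathbb Z/3$. The three vertices $a$ are called *walls*. The edges are called *cells*.

* A cell without a head leads from $a$ or $a^-$ to $a^-$, or from $b^+$ to $b^+$ or $b$.
* A cell with a head leads from $a$ or $a^-$ to $b$ or $b^+$, **where $a\ne b$**. It carries a state of the machine described below.

Every cell also carries an arbitrary *public letter* from the alphabet of $\Sigma$ and an arbitrary private symbol. The private symbols form a data track, a buffer track over the alphabet of $\Sigma$, a track for marks, and work tracks.

A *chamber* is a path from a wall $a$ to a wall $b$ with no wall inside. It has exactly one head, and $a\ne b$. The cell with the head determines $a$ and $b$, and shows whether it is an end cell.

There are two special states $q_0,q_1$, allowed only on a first cell. A chamber whose head is in one of them is *ready*.

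Suppose the data of a ready chamber form a record. Its *content* is $w'$ if the record has the second type and the state is $q_1$, and is $w$ otherwise. A ready chamber is *valid* if:

* its data form a record whose content is not the symbol $0$;
* the length of the content is congruent to $b-a$ modulo $3$;
* its public word is nonzero in $\Sigma$.

### 6.3. The machine

From a ready chamber the machine performs a *round* of four stages.

**Stage 1.** The machine neither reads nor changes public letters. It rejects if one of the first two conditions of validity fails. Otherwise it clears the marks and does one of the following.

* (i) If the record has the second type, it replaces the data by the code of the content followed by symbols $\square$.
* (ii) If the data are $[w]\square^j$ with $j>0$, it puts a *deletion mark* on the last cell but one.
* (iii) If the data are $[w]$ with $|w|>1$, it writes $w=w_1w_2$ with lengths $1+1$, $2+2$, $1+4$ or $2+5$, and puts a *splitting mark* on the last cell of $[w_1]$.
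* (iv) If the data are $[y]$ for a letter $y$, it leaves them unchanged.

It then writes in the buffer the lexicographically first nonzero word of $\Sigma$ that has the length of the chamber and a seam just after the marked cell. If there is no mark, it takes the first such word in letters of the first kind.

**Stage 2.** In one pass from left to right, it exchanges the public letter and the buffer letter in each cell.

**Stage 3.** It returns to the first cell and tests whether the buffer word is zero in $\Sigma$. If so, it rejects. Otherwise it resets the buffer and all work tracks to fixed symbols and returns to the first cell. Public letters are neither read nor changed.

**Stage 4.** It moves right to the first mark, if there is one. It rejects unless the public letters of this cell and the next cell of the chamber form a seam. It also rejects if a deletion mark is not on the last cell but one. Otherwise it acts as follows.

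* At a deletion mark, it removes the last cell.
* At a splitting mark, it puts a wall between the two cells and gives each of them a head. The new wall is the element $c\in\mathbb Z/3$ different from $a$ and $b$.

Finally, also when there was no mark, each head moves to its first cell and enters $q_0$.

The computations in Stages 1 and 3 take linear space, by Proposition 6.1. We let them initialize their work tracks and implement them by Proposition 2.1. All other motions are single passes. Consequently, **from any chamber whatever**, the machine either rejects or reaches one or two ready chambers.

### 6.4. Defining relations

Let $S$ be generated by the cells, with non-paths forbidden and with the following relations.

**(A)** The steps of the machine, including splitting and deletion. A rejecting head is zero.

**(B)** The relations of $\Sigma$, applied to the public letters of two adjacent cells without heads whose common vertex is not a wall. Everything else in these cells is unchanged.

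**(C)** The state $q_0$ may be replaced by $q_1$.

Each relation involves at most two adjacent cells on either side. So $S$ is finitely presented.

## 7. Reduction to canonical form

We define a *value* in $Q$ for paths between walls.

* A valid ready chamber has its content as value, and any other ready chamber has value zero.
* A chamber that is not ready is run until it is rejected or gives one or two ready chambers. Its value is zero in the first case and the product of their values in the second.
* The value of a path between walls is the product of the values of its chambers.

**Proposition 7.1 (On the value).** *The value is an invariant.*

**Proof.** *Relations* (A). A step from a chamber that is not ready preserves the value by definition. An invalid ready chamber is rejected in Stage 1 or 3.

A round from a valid chamber produces chambers whose public words are factors of the nonzero word prepared in Stage 1. It keeps the content $w$ or splits it as $w_1w_2$. In the second case
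$$|w_1|\equiv|w_2|\equiv-|w|\equiv a-b\equiv c-a\equiv b-c\pmod3 .$$
So the new chambers are valid, and the value is preserved.

*Relations* (C). The two contents either coincide or are the sides of a relation of $Q$. If $w'$ is a word, then $|w|\equiv|w'|\pmod3$, so both chambers are valid or both are invalid, and the values agree. If $w'$ is $0$, both values are zero.

*Relations* (B). For a ready chamber the assertion is clear. Otherwise, compare the runs from two chambers that differ by a relation of $\Sigma$ at one pair of cells.

Suppose first that the head is in Stage 1, or in Stage 2 to the left of the pair. The runs make the same moves until the end of Stage 2, unless both reject. At that moment the chambers differ only in their buffer words, which are equal in $\Sigma$. Stage 3 is now performed from its beginning, so its test is correct. It either rejects both chambers or makes them identical. Likewise, if the pair is forbidden, it enters the buffer and the run is rejected.

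In all remaining cases the pair stays on the public track to the end of the round. The machine reads only the kinds of its letters, so the two runs make the same moves. The pair is not a seam, so it is neither separated by a splitting nor affected by a deletion. The resulting ready chambers therefore differ only by the same relation of $\Sigma$, and their values agree. A forbidden pair survives in the same way and makes one of them invalid. ∎

For a letter $y$ of $Q$, let $\Phi_a(y)$ be the ready chamber from $a$ to $a+1$ with data $[y]$ that results from a successful round of type (iv). It is uniquely determined: Stages 1 and 2 fix its marks and public word, and Stage 3 resets the other tracks. Put
$$\Phi_a(y_1\cdots y_r)=\Phi_a(y_1)\,\Phi_{a+1}(y_2)\cdots\Phi_{a+r-1}(y_r).$$

**Proposition 7.2 (On the canonical form).** *A valid ready chamber starting at $a$ with content $w$ equals $\Phi_a(w)$ in $S$. Every chamber starting at $a$ equals zero or $\Phi_a(w)$, where $1\le|w|\le14$ and $|w|$ does not exceed the number of its cells.*

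**Proof.** Perform rounds repeatedly. Case (i) occurs at most once, cases (ii) and (iii) shorten the chambers, and case (iv) gives a chamber $\Phi_c(y)$. This proves the first assertion.

An arbitrary chamber gives zero or at most two ready chambers, without gaining cells. Invalid ones are zero. The content of a valid one has at most seven letters, and each letter occupies at least one cell. ∎

**Proposition 7.3 (On the embedding in $S$).** *We have $\Phi_a(w)=0$ if and only if $w=0$ in $Q$, and $\Phi_a(w)=\Phi_a(w')$ if and only if $w=w'$ in $Q$. The map $z\mapsto\Phi_0(\psi(z))$ embeds $T$ in $S$.*

**Proof.** The value of $\Phi_a(w)$ is $w$, which gives both implications from $S$ to $Q$.

Conversely, let $w=w'$ be a defining relation of $Q$. Take a ready chamber from $a$ to $a+|w|$ with a nonzero public word and data $[w]\sim[w']\square^j$, for large $j$. It exists because $3\nmid|w|$. In state $q_0$ it equals $\Phi_a(w)$. In state $q_1$ it equals $\Phi_a(w')$, or zero if $w'$ is $0$. Relation (C) identifies the two. Relations of $Q$ preserve length modulo $3$, so this argument applies in any context.

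The last assertion follows from Proposition 5.2 and the fact that $|\psi(z)|=15$ is divisible by $3$. ∎

**Proposition 7.4 (On powers).** *Let $u,v$ be words in the cells, with $u$ nonempty and $|v|\le1$. Then $u(vu)^{n-1}=0$ in $S$. If $|uv|\le14$, then $uvu=0$.*

**Proof.** Assume $uvu\ne0$. Then $uv$ is a closed path, and all its vertices lie on $u$.

Suppose it has no wall. A cell with a head leads to a vertex $b^+$, and from there no cell with a head can be reached without passing a wall. So the closed path has no heads. Relations (B) then apply along all of $uvu$, and Proposition 6.1(2) gives $uvu=0$, a contradiction.

Hence we can cut $u$ at its first and last walls, writing $u=pu_0s$. The word $v_0=svp$ is empty or is a single chamber. The path $u_0v_0$ is closed and nonempty, while the two walls of a chamber are different. Therefore $u_0$ is nonempty.

Both $u_0$ and $v_0$ are factors of $uvu$. By Proposition 7.2 they can be replaced by $\Phi_a(U)$ and $\Phi_b(V)$, where $U$ is nonempty, $|V|\le14$ and $|UV|\le|uv|$. For every $r\ge1$ we get
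$$u(vu)^r=p\,u_0(v_0u_0)^r\,s=p\,\Phi_a\bigl(U(VU)^r\bigr)\,s .$$
Both assertions now follow from Propositions 5.3 and 7.3. ∎

## 8. The number of generators. Completion of the proof

A morphism $h$ of free monoids is *uniform* if the images of all letters, called *codewords*, have the same positive length $\ell$. We call it *synchronizing* if the codewords are distinct and a codeword occurs in $h(w)$ only as one of the blocks of $h(w)$.

Brandenburg [2] proved that every finite alphabet admits a uniform morphism into three letters taking square-free words to square-free words. See also [1, 3, 4] for morphisms of this kind.

**Proposition 8.1 (On codes).** *Every finite alphabet has a uniform synchronizing morphism into three letters taking square-free words to square-free words. It also has one into two letters taking square-free words to cube-free words.*

**Proof.** Let $h$ be Brandenburg's morphism. Its codewords are distinct, since $h(ab)$ is square-free for $a\ne b$.

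Suppose $h(a)=qr$, $h(b)=pq$ and $h(c)=rs$, with $q,r$ nonempty. Then $h(ba)$ contains $qq$ and $h(ac)$ contains $rr$, so $a=b=c$. Thus $h(a)$ occurs strictly inside its own square and is a proper power. This is impossible, so $h$ is synchronizing.

For two letters, compose $h$ with the morphism $g$ whose codewords are
$$001011011,\qquad 001101011,\qquad 001101101 .$$
The factor $00$ occurs in $g(w)$ only at the beginnings of blocks. Hence the composition is synchronizing.

A factor of $g(w)$ without $00$ lies in $010110110$, $011010110$ or $011011010$, and these words contain no cube. In a cube containing $00$, this factor repeats at the distance of one period. The period is therefore divisible by $9$, and the cube contains $g(uu)$ as a sequence of whole blocks, for some nonempty $u$. Then $w$ contains a square. ∎

**Proof of Theorem 1.1.** Apply Proposition 8.1 to the alphabet of $S$. In case 1 take the ternary code $h$ and put $e=2$. In cases 2 and 3 take the binary code and put $e=3$.

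Define $R$ on these three or two generators by the following finitely many relations:

* the images under $h$ of the relations of $S$;
* $z=0$ for each word $z$ of length at most $6\ell$ that is not a factor of any $h(w)$ with $w\ne0$ in $S$.

Let $w\ne0$ in $S$. By synchronization, the relations of the first group act on $h(w)$ exactly as the relations of $S$ act on $w$. Those of the second group never become applicable. So $h$ embeds $S$ in $R$, and $R$ contains $T$ by Proposition 7.3.

It remains to show that $z^n=0$ for every nonempty word $z$. We may assume $z^e\ne0$.

If $|z|<2\ell$, then $z^e$ is a factor of some $h(w)$ with $w\ne0$, and we may take $|w|\le7$. By Proposition 8.1, $w$ contains a square. Then $w=0$ by the second assertion of Proposition 7.4, a contradiction.

So $|z|\ge2\ell$. The second group of relations and synchronization give three properties of nonzero words of $R$:

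* every factor of length $2\ell$ contains a codeword;
* different occurrences of codewords do not overlap;
* the $\ell$ letters following or preceding a codeword, when present, form a codeword.

Hence $z=p\,h(u)\,s$ with $u$ nonempty and $|p|,|s|<\ell$. In the nonzero word $z^2$, the factor $sp$ stands between two codewords and has length less than $2\ell$. It is therefore $h(v)$ with $|v|\le1$. By Proposition 7.4,
$$z^n=p\,h\bigl(u(vu)^{n-1}\bigr)\,s=0 .\qquad ∎$$

**Proof of Corollary 1.2.**

1. Apply Theorem 1.1 to a countably infinite semigroup in which all products are zero. The excluded cases give finite semigroups. This is clear for $m=1$ or $n=1$, and every binary word of length four contains a square.

2. Take generators $x_1,x_2,\dots$ with $x_i^{\,i}=0$ and $x_ix_j=0$ for $i\ne j$. This is a recursively presented nilsemigroup of infinite index. Apply Theorem 1.1(3).

3. Take generators $x_1,x_2,\dots$ with all products zero, and put $x_i=0$ for $i$ in a recursively enumerable undecidable set. The embedding $z\mapsto h(\Phi_0(\psi(z)))$ is computable on words. So equality to zero in $R$ is undecidable.

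4. List all recursively enumerable presentations on disjoint countable alphabets. Add to each the relations $w^n=0$ for all nonempty words $w$, and make all products of generators from different alphabets zero. The resulting semigroup is recursively presented, satisfies $x^n=0$, and contains every recursively presented semigroup with this identity. Apply Theorem 1.1. ∎

## 9. Further questions

Theorem 1.3 treats only identities of the form $W=0$, and Theorem 1.1 preserves only the identities $x^n=0$. The arguments above do not settle the following extensions.

**Question.** *Does every finitely based variety of nilsemigroups that is not locally finite contain an infinite finitely presented semigroup?*

**Question.** *For which avoidable words $W$ does every recursively presented semigroup with the identity $W=0$ embed in a finitely presented semigroup with this identity?*

The numbers of generators in Theorem 1.1 are optimal, but the number of relations is very large. It would be interesting to find an infinite semigroup with $x^2=0$ whose presentation is short enough to write out.
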